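# Random spanning forests of random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_n$ be a uniformly random $d$-regular graph on $n$ vertices, $d\ge3$, and let $F_n$ be a spanning forest of $G_n$ chosen with probability proportional to $\beta^{|F_n|}$. We find the scaling limit of $F_n$ for every $\beta>1/(d-2)$ and throughout the critical window. In the supercritical phase, the giant tree converges to the Brownian continuum random tree and its size has $3/2$-stable fluctuations. The remaining trees are critical: the largest of them have order $n^{2/3}$ vertices and converge to independent continuum random trees. These results follow from a comparison, in total variation, with an exactly solvable model of forest-weighted graphs. The main tool is a form of small subgraph conditioning that needs no second moment calculation.

## 1. Introduction

A *spanning forest* of a graph is an acyclic set $F$ of its edges. The *trees* of $F$ are its components, isolated vertices included, and $\#T$ is the number of vertices of a tree $T$. For $\beta>0$, the *arboreal gas* on a graph $G$ gives each spanning forest $F$ probability $\beta^{|F|}/Z(G)$. The case $\beta=1$ is the uniform spanning forest, and the limit $\beta\to\infty$ is the uniform spanning tree.

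Fix $d\ge3$ and let $n\to\infty$ with $dn$ even. Let $G_n$ be a uniformly random simple $d$-regular graph on $[n]$, and let $F_n$ be the arboreal gas on $G_n$. List the trees of $F_n$ in decreasing order of size as $T_n^1,T_n^2,\dots$.

For a tree $T$, let $\overline T$ be its vertex set with the uniform probability measure and with graph distances multiplied by $\sigma/\sqrt{\#T}$, where $\sigma^2=(d-2)/(d-1)$. Let $\mathcal T^1,\mathcal T^2,\dots$ be independent Brownian continuum random trees, each coded by twice a standard Brownian excursion. Put
$$
\beta_c=\frac1{d-2},\qquad \theta=1-\frac{d-1}{d(d-2)\beta-1},\qquad \gamma=\frac{d}{d(d-2)\beta-1}\sqrt{\frac{d-1}{2\pi(d-2)}} .
$$
Let $(Y_t)_{0\le t\le1}$ be the centred $3/2$-stable process with Lévy measure $\gamma x^{-5/2}dx$ on $(0,\infty)$, independent of the $\mathcal T^i$. Its jumps are $J_1>J_2>\cdots$.

**Theorem 1.1.** *The following limits hold in distribution in the product topology, with the Gromov–Hausdorff–Prokhorov topology on trees.*

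*(a) If $\beta>\beta_c$ is fixed, then*
$$
\left(\frac{\#T_n^1-\theta n}{n^{2/3}},\ \Big(\frac{\#T_n^{i+1}}{n^{2/3}}\Big)_{i\ge1},\ \big(\overline{T^i_n}\big)_{i\ge1}\right)\to\big(-Y_1,\ (J_i)_{i\ge1},\ (\mathcal T^i)_{i\ge1}\big).
$$

*(b) If $\beta=\beta_c(1+\lambda n^{-1/3})$ with $\lambda\in\mathbb R$ fixed, then $(n^{-2/3}\#T_n^i,\overline{T_n^i})_{i\ge1}\to(J_i,\mathcal T^i)_{i\ge1}$. Here $\gamma$ is evaluated at $\beta_c$, and $Y$ is conditioned on $Y_1=d\lambda/(d-1)$.*

In particular, the uniform spanning forest of a random cubic graph is exactly critical. For $d\ge4$ it has a giant tree covering a proportion $d(d-3)/(d^2-2d-1)$ of the vertices.

Theorem 1.1 follows from a result that identifies the whole law of $F_n$. Writing $(d)_k=d(d-1)\cdots(d-k+1)$, let $\pi_n$ be the law on forests with vertex set $[n]$ given by
$$
\pi_n(F)\propto\beta^{|F|}\,(dn-2|F|-1)!!\prod_{v\in[n]}(d)_{\deg_F(v)} .
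$$

**Theorem 1.2.** *In both cases of Theorem 1.1, the total variation distance between the law of $F_n$ and $\pi_n$ tends to zero. Moreover, $\log\big(Z(G_n)/\mathbf EZ(G_n)\big)$ is tight, and the law of $G_n$ biased by $Z(G_n)$ is mutually contiguous with the uniform law.*

Both theorems concern the joint randomness of the graph and the forest. We do not treat irregular degree sequences, for which we do not expect contiguity in the supercritical phase.

### 1.1. Related work

Our starting point is the work of Addario-Berry and Barrett [1], who proved that the spanning tree of a random tree-weighted graph with given degrees converges to the continuum random tree. In their model $\beta=\infty$, and the graph is biased by its number of spanning trees. Here $\beta$ is finite and the graph is unbiased. Continuum random tree limits for uniform spanning trees of high-dimensional graphs were obtained in [21, 3]. Those proofs use Wilson's algorithm, which is not available for the arboreal gas.

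On the complete graph, the component sizes of random forests were found by Łuczak and Pittel [17], and the critical window was studied by Martin and Yeo [19]. They exhibit a striking feature: unlike in percolation, the complement of the giant remains critical throughout the supercritical phase. To our knowledge, Theorem 1.1 is the first proof of this scaling picture on graphs of bounded degree.

Bauerschmidt, Crawford and Helmuth [5] proved percolation and power-law correlations on $\mathbb Z^k$, for $k\ge3$ and large $\beta$. Easo [11] and Ray and Xiao [22] solved the model on wired regular trees. For random regular graphs, Bencs and Csikvári [6] computed $\lim n^{-1}\log Z(G_n)$.

Contiguity results of this kind usually come from the small subgraph conditioning method of Robinson and Wormald [23]. For spanning trees, the required second moment was computed by Greenhill, Isaev and Liang [14].

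We borrow several ideas. The determinant in Lemma 4.1 is a form of the fermionic formula of Caracciolo, Jacobsen, Saleur, Sokal and Sportiello [7], and is close to the half-edge model of [6]. Its stability comes from Marcus, Spielman and Srivastava [18]. Negative dependence for forests is studied in [9, 25], and we claim no priority for that lemma. The extrapolation in Section 4.2 is in the spirit of the polynomial method of [8].

### 1.2. Overview of the proof

Biasing the configuration model by $Z$ gives a *forest-weighted graph*, whose forest has law $\pi_n$. We solve this model in Section 2. We also show there that its short cycle counts are asymptotically independent of its forest. To remove the bias, it is then enough to show that $Z/\mathbf EZ$ is essentially a function of these counts.

Section 3 gives a general criterion for this. It suffices that a random switching change $\log Z$ by $O(n^{-1/2})$ in $L^2$, under every law that switchings distort by a bounded factor. In the critical window we check the criterion by comparison with percolation.

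In the supercritical phase we check it only after adding an external field $h\ge n^{-1/4}$. The partition function is a real-rooted polynomial in $h$. We use this in Section 4 to show that exactly one of its zeros is close to the origin, and hence to recover its value at $h=0$ up to a factor $1+o(1)$.

The theorems are proved in Section 5, and the switching estimates in the appendices.

## 2. Forest-weighted graphs

Let $N=dn$. The *half-edges* are the elements of $[n]\times[d]$, and $v(\alpha)$ is the vertex of the half-edge $\alpha$. We view a matching $M$ of half-edges as a multigraph on $[n]$, and call unmatched half-edges *stubs*. The partner of $\alpha$ in $M$ is denoted $\alpha^*$.

Let $\mathbf Q$ be the uniform law on perfect matchings, and let $X_\ell$ be the number of cycles of length $\ell$. The event $\mathcal S=\{X_1=X_2=0\}$ has probability bounded away from zero, and conditioning on it gives $G_n$. Put $L=Z(M)/\mathbf E_{\mathbf Q}Z$.

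The *forest-weighted graph* is the pair $(M,F)$ with law
$$
\mathbf P(M,F)=\mathbf Q(M)\,\beta^{|F|}/\mathbf E_{\mathbf Q}Z,\qquad F\subset M\text{ a forest}.
$$
Under $\mathbf P$, the matching $M$ has law $L\,\mathbf Q$. The forest has law proportional to $\beta^{|F|}(N-2|F|-1)!!$, which becomes $\pi_n$ when half-edge labels are forgotten. Given $F$, the stubs of $F$ are matched uniformly.

**Proposition 2.1.** *The conclusions of Theorem 1.1 hold for a forest with law $\pi_n$.*

*Proof.* Let $j!\,u_j$ be the number of matchings on $j$ labelled vertices that form a tree. Such a tree has $(d-2)j+2$ stubs, and rooting it at a stub gives a $(d-1)$-ary tree. Therefore
$$
u_j=\frac{d^j\binom{(d-1)j}{j}}{((d-2)j+1)((d-2)j+2)},
$$
and a uniform such tree is a $\mathrm{Bin}(d-1,\frac1{d-1})$ Bienaymé tree conditioned to have $j$ vertices. The offspring variance is $\sigma^2$.

Let $U(x)=\sum_ju_jx^j$, and let $y$ solve $y=dx(1+y)^{d-1}$. Vertex-rooted and edge-rooted trees have generating functions $xU'(x)=y(1+y)/d$ and $y^2/2$, and $U$ is their difference. At the radius of convergence $x_0$ we have $y=1/(d-2)$, so $U(x_0)=1/(2d(d-2))$.

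Let $\xi_1,\xi_2,\dots$ be independent with $\mathbf P(\xi_i=j)=u_jx_0^j/U(x_0)$. Their mean is $m=2(d-1)/(d-2)$, and Stirling's formula gives
$$
\mathbf P(\xi_i=j)\sim\frac{2d}{d-2}\sqrt{\frac{d-1}{2\pi(d-2)}}\;j^{-5/2}.
$$

There are $(n!/k!)[x^n]U(x)^k$ forests with $k$ trees, and each has $n-k$ edges. So the tree sizes, in random order, are distributed as $(\xi_1,\dots,\xi_{\mathcal K})$ conditioned to sum to $n$. Here $\mathcal K$ is an independent negative binomial variable:
$$
\mathbf P(\mathcal K=k)\propto\frac{\Gamma(r+k)}{k!}z^k,\qquad r=\frac{(d-2)n+1}2,\quad z=\frac1{d(d-2)\beta}<1 .
$$
Given their sizes, the trees are independent and uniform. We have $m\,\mathbf E\mathcal K=(1-\theta)n+O(1)$ and $\mathbf E\mathcal K\cdot\mathbf P(\xi_1=j)\sim\gamma nj^{-5/2}$.

The conditioning event has probability at least $n^{-3}$ for large $n$. In case (a) this follows by making one summand large, and in case (b) from Gnedenko's local limit theorem. Hence, even after conditioning, $|\mathcal K-\mathbf E\mathcal K|\le n^{3/5}$ with high probability. Fix a value $k$ in this range.

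In case (a), $n-mk=\theta n+o(n^{2/3})$. By the condensation theorem of Armendáriz and Loulakis [4] (see also [15, Theorem 19.34]), deleting the largest summand leaves a vector within $o(1)$ in total variation of $(\xi_1,\dots,\xi_{k-1})$. The centred partial sums of this vector, divided by $n^{2/3}$, converge to $Y$. The largest summand is $n$ minus the sum of the others.

In case (b), $n-mk=(d\lambda/(d-1)+o(1))n^{2/3}$. By the local limit theorem, the rescaled centred partial sums converge to the bridge of $Y$ with this endpoint [16].

This gives the limits of the sizes. The limits of the shapes follow from Aldous's theorem for conditioned Bienaymé trees [2]. ∎

The next proposition extends the Poisson approximation of [1] to cycles of any fixed length, in our setting.

**Proposition 2.2.** *Fix $\ell_0$. Under $\mathbf P$, the conditional law of $(X_1,\dots,X_{\ell_0})$ given $F$ converges in probability, in total variation, to a deterministic law.*

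*Proof.* Let $p_i(F)$ be the number of ordered pairs of distinct stubs whose vertices are at distance $i$ in $F$. We first show that $p_i(F)/n$ converges in probability to a constant.

This quantity is a sum over the trees $T$ of $F$, and $T$ contributes $O(\#T)$. For each $j$, the number of trees of size $j$ divided by $n$ converges to a constant, since binomial concentration survives a conditioning of polynomial probability. For a uniform tree with $j\to\infty$ vertices, $p_i(T)/j$ converges in probability to a constant by the law of large numbers for fringe subtrees [15, Theorem 7.11]. Treating small and large trees separately proves the claim.

Let $N'=(d-2)n+2k$ be the number of stubs, where $k$ is the number of trees. A cycle of $M$ alternates between $j\ge1$ new edges and $j$ paths of $F$, possibly of length zero. Thus
$$
\mathbf E(X_\ell\mid F)=\sum_{j=1}^{\ell}\frac1{2j}\sum_{i_1+\dots+i_j=\ell-j}\ \prod_{t=1}^j\frac{p_{i_t}(F)}{N'}+O(1/n).
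$$

In the joint factorial moments, tuples of vertex-disjoint cycles contribute the corresponding products of these means, up to $O(1/n)$. Now consider a union of distinct cycles that are not all disjoint, and suppose it has $j$ new edges. It has more edges than vertices, so deleting the new edges leaves a forest with at most $j-1$ components. Such unions contribute $O(n^{j-1}n^{-j})$. The method of moments now gives independent Poisson limits with deterministic means. ∎

## 3. Small subgraph conditioning from switchings

For half-edges $\alpha,\eta$, let $M^{\alpha\eta}$ be the image of $M$ under the transposition of $\alpha$ and $\eta$. We call this a *switching*. A law $\nu$ on perfect matchings is *$K$-tame* if $\nu(M^{\alpha\eta})\le K\nu(M)$ for all $M,\alpha,\eta$. Write $\Delta f=f(M^{\alpha\eta})-f(M)$, where $\alpha$ and $\eta$ are independent and uniform.

A sequence $f=(f_n)$ of functions on perfect matchings is *smooth* if it has the following three properties.

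1. The value $f_n(M)$ depends only on the isomorphism class of the multigraph $M$.
2. The increments $|\Delta f_n|$ are uniformly bounded.
3. For each $K$ there is $C$ such that $\mathbf E_\nu(\Delta f_n)^2\le C/n$ for all large $n$ and all $K$-tame $\nu$.

Linear combinations of smooth sequences are smooth.

**Proposition 3.1.** *Let $f$ be smooth.*

*(a) For every real $s$, $\sup_n\mathbf E_{\mathbf Q}\exp\big(s(f-\mathbf E_{\mathbf Q}f)\big)<\infty$.*

*(b) For every $\varepsilon>0$ there are $\ell_0$ and functions $\varphi_n$ such that, for all large $n$,*
$$
\mathbf Q\big(|f-\varphi_n(X_1,\dots,X_{\ell_0})|>\varepsilon\big)\le\varepsilon .
$$

*Proof.* Write $M=\varpi(M_0)$, where $M_0$ is fixed and $\varpi$ is a uniform permutation of the half-edges. A switching multiplies $\varpi$ by a transposition.

(a) The modified logarithmic Sobolev inequality for random transpositions [13] states that $\mathrm{Ent}(\phi)\le CN\,\mathbf E[\Delta\phi\,\Delta\log\phi]$ for positive $\phi$. Take $\phi=e^{sf}$ with $|s|\le s_0$. The law $\nu\propto e^{sf}\mathbf Q$ is $K$-tame, with $K$ depending only on $s_0$ and the bound on $|\Delta f|$. Therefore
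$$
\mathrm{Ent}(e^{sf})\le CNs^2\,\mathbf E_{\mathbf Q}[e^{sf}]\;\mathbf E_\nu(\Delta f)^2\le Cs^2\,\mathbf E_{\mathbf Q}[e^{sf}],
$$
where $C$ depends on $s_0$. With $\Lambda(s)=\log\mathbf E_{\mathbf Q}e^{s(f-\mathbf Ef)}$, this reads $(\Lambda(s)/s)'\le C$. Hence $\Lambda(s)\le Cs^2$ for $|s|\le s_0$.

(b) On the isotypic component indexed by a partition $\mu$ of $N$, the random transposition operator has eigenvalue [10]
$$
N^{-2}\sum_i\mu_i(\mu_i-2i+2)\le\mu_1/N .
$$
Let $f^{(j)}$ be the projection of $f$ onto the components with $\mu_1\ge N-j$. Then
$$
\mathbf E_{\mathbf Q}(f-f^{(j)})^2\le\frac N{2j}\,\mathbf E_{\mathbf Q}(\Delta f)^2\le\frac Cj .
$$

By [12, Theorem 7], $f^{(j)}$ is a linear combination of indicators that $\varpi$ takes prescribed values at $j$ prescribed points. The projection commutes with left and right multiplication. So $f^{(j)}$ is unchanged by averaging over the stabilizer of $M_0$, and by averaging over relabellings of the vertices and of the half-edges at each vertex.

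The first average turns each indicator into a polynomial of degree at most $j$ in the edge indicators of $M$. The second turns it into a linear combination of counts of subgraphs with at most $j$ edges. These counts are determined by the number of balls of radius $j$ of each isomorphism type.

With probability $1-O(1/n)$, no connected subgraph with at most $20j$ edges contains two cycles. On this event, the numbers of balls are determined by $n$ and $X_1,\dots,X_{2j+1}$. Take $j$ large and apply Chebyshev's inequality. ∎

## 4. Concentration of the partition function

### 4.1. An external field

For $h\ge0$, put $b=1+\beta$ and $a=1+h+\beta d$. For any matching $M$, let $h_v=h+\beta\cdot\#\{\text{stubs at }v\}$ and
$$
Z_h(M)=\sum_{F\subset M}\beta^{|F|}\prod_{T\text{ tree of }F}\Big(1+\sum_{v\in T}h_v\Big).
$$
If $M$ is perfect, then $Z_0(M)=Z(M)$.

A *piece* of $M$ is either a non-loop edge, of weight $\beta b$, or an oriented cycle of length $\ell\ge1$, of weight $\beta^\ell$. Every cycle has two orientations, including loops and cycles of length two.

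Let $(\epsilon_e)$ be independent variables with values $\pm\sqrt{\beta b}$ and mean $\beta$. Writing $\delta_u$ for the coordinate vectors, set
$$
A=aI-\sum_{e=uv\in M}\epsilon_e(\delta_u\delta_v^{\mathsf T}+\delta_v\delta_u^{\mathsf T}).
$$

**Lemma 4.1.** *We have*
$$
Z_h(M)=\mathbf E\det A=\sum_{\mathcal C}a^{\,n-|V(\mathcal C)|}\prod_{c\in\mathcal C}(-\mathrm{weight}(c)),\tag{4.1}
$$
*where $\mathcal C$ ranges over sets of vertex-disjoint pieces. For positive semidefinite $B_1,\dots,B_j$, the polynomial $\mathbf E\det(A+\sum_it_iB_i)$ is real stable in $(t_i)$.*

*Proof.* The second equality is the expansion of the determinant over permutations.

For the first, note that $A_0=\mathbf EA$ is $\mathrm{diag}(1+h_v)$ plus $\beta$ times the Laplacian of $M$. The variables $\epsilon_e-\beta$ are centred with variance $\beta$. So
$$
\mathbf E\det A=\sum_D(-\beta)^{|D|}\det A_0\big[[n]\setminus V(D)\big],
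$$
where $D$ ranges over sets of vertex-disjoint non-loop edges.

By the matrix-forest theorem, this minor is a weighted count of forests. Each tree either contains exactly one vertex of $V(D)$, or contains none and has a root $v$ of weight $1+h_v$. Adding back $D$, we are summing $\beta^{|F|}$ over forests in which every tree has one mark. The mark is either a vertex $v$, of weight $1+h_v$, or an edge, of weight $-1$. A tree has one more vertex than it has edges, so its possible marks have total weight $1+\sum_{v\in T}h_v$.

For stability, let $q_e=(\beta b)^{1/4}(\delta_u+\mathrm{sgn}(\epsilon_e)\delta_v)$. Then $A=A_1-\sum_eq_eq_e^{\mathsf T}$ with $A_1$ deterministic and diagonal. By [18, Lemma 4.2], our polynomial is obtained from
$$
\det\Big(A_1+\sum_it_iB_i+\sum_es_e\,\mathbf E[q_eq_e^{\mathsf T}]\Big)
$$
by applying $\prod_e(1-\partial_{s_e})$ and setting all $s_e=0$. This determinant is real stable, and both operations preserve real stability [18, Section 3]. ∎

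Consequently, for perfect $M$ there are $0<\zeta_1\le\dots\le\zeta_n$ such that
$$
Z_h=Z_0\prod_i(1+h/\zeta_i),\qquad\sum_i1/\zeta_i=n.\tag{4.2}
$$
The second identity holds because the tree sizes of every forest sum to $n$.

Suppose now that $\beta>\beta_c$. Let $\psi(t)=\beta t/(b+t)$, and let $w=w(h)$ be the positive root of $w=h+(d-1)\psi(w)$. It is smooth on $[0,1]$, and $w(0)=(d-2)\beta-1$. Put
$$
g=\frac1{b+w},\qquad\kappa_1=\beta g,\qquad\kappa_2=\beta bg^2 .
$$
Then
$$
\frac1g=a-(d-1)\beta bg,\qquad(d-1)\kappa_1=1-\frac hw,\qquad(d-1)\kappa_2\le\frac b{(d-1)\beta}<1.\tag{4.3}
$$
Define $\phi(h)=-\log g+(1-d/2)\log(1-\kappa_2)$. Differentiating gives
$$
\phi'(h)=\frac g{1-\kappa_2}=\frac1{a-d\beta bg},\qquad\phi'(0)=1-\theta .
$$

**Lemma 4.2.** *For fixed $\beta>\beta_c$, we have $\mathbf E_{\mathbf Q}Z_h\asymp h\,e^{n\phi(h)}$ uniformly in $h\in[n^{-1/2},1]$.*

*Proof.* A given set of $j\le n$ disjoint pairs lies in $M$ with probability $\prod_{i<j}(N-1-2i)^{-1}$. This equals $\mathbf EV^{-j}$, where $V$ is chi-square with $N+1$ degrees of freedom.

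Two given vertices support $d^2$ possible edges, and $\ell$ given vertices support $(\ell-1)!\,(d(d-1))^\ell$ possible oriented cycles. With $c=d\sqrt{\beta b}$, formula (4.1) therefore gives
$$
\mathbf E_{\mathbf Q}Z_h=n!\,[x^n]\;\mathbf E\Big[e^{ax-c^2x^2/(2V)}\Big(1-\frac{d(d-1)\beta x}V\Big)\Big].
$$

Let $t=\mathcal N/\sqrt V$, with $\mathcal N$ an independent standard Gaussian. Then $e^{-c^2x^2/(2V)}=\mathbf E(e^{ictx}\mid V)$. The density of $t$ is proportional to $(1+t^2)^{-(N+2)/2}$, and $\mathbf E(1/V\mid t)=(1+t^2)/N$. Hence
$$
\mathbf E_{\mathbf Q}Z_h=C_n\int_{\mathbb R}R(t)^n\Big(1-\frac{(d-1)\beta(1+t^2)}{a+ict}\Big)\frac{dt}{1+t^2},\qquad R(t)=\frac{a+ict}{(1+t^2)^{d/2}},
$$
where $C_n\asymp\sqrt n$.

By (4.3), $t_0=i\sqrt{\kappa_2}$ is a critical point of $R$, and $R(t_0)=e^{\phi(h)}$. The bracket in the integrand equals $h/w$ at $t_0$. Shift the contour to $t_0+\mathbb R$. For real $u$, with $q=u^2/(1-\kappa_2)^2$,
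$$
\Big|\frac{R(t_0+u)}{R(t_0)}\Big|^2\le\frac{1+d^2\kappa_2q}{(1+2(1+\kappa_2)q)^{d/2}}\le\frac{1+d^2\kappa_2q}{1+d(1+\kappa_2)q}.
$$
Since $(d-1)\kappa_2$ is bounded away from $1$, the modulus has a unique, nondegenerate maximum at $u=0$, uniformly in $h\in[0,1]$. Laplace's method gives $\mathbf E_{\mathbf Q}Z_h=e^{n\phi(h)}(B(h)h+O(1/n))$ with $B(h)\asymp1$. ∎

The following proposition is our main estimate. Its two parts are proved in Appendices A and B.

**Proposition 4.3.** *(a) If $\beta>\beta_c$ is fixed and $h=h_n\in[n^{-1/4},1]$, then $\log Z_h$ is smooth.*

*(b) If $\beta=\beta_c(1+\lambda n^{-1/3})$, then $\log Z$ is smooth.*

### 4.2. Removing the field

**Proposition 4.4.** *In both cases of Theorem 1.1, there is a smooth $f$ such that $\mathbf E_{\mathbf Q}\big|L-e^f/\mathbf E_{\mathbf Q}e^f\big|\to0$.*

*Proof.* In case (b), take $f=\log Z$. Assume from now on that $\beta>\beta_c$ is fixed.

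For a function $u$, let
$$
\mathcal D_hu=\sum_{j=1}^9(-1)^{j-1}\binom9ju(jh).
$$
This equals $u(0)+O(h^9)$ if $u$ is infinitely differentiable near $0$. By (4.2) and the formula $\log(1+x)=\int_0^\infty(1-e^{-xt})e^{-t}\,dt/t$,
$$
\Sigma(h):=\mathcal D_h\log Z-\log Z_0=\sum_i\Phi(h/\zeta_i),\qquad\Phi(x)=\int_0^\infty(1-e^{-xt})^9e^{-t}\,\frac{dt}t .
$$
The function $\Phi$ is positive and increasing. It satisfies $\Phi(x)\asymp x^9$ on $(0,1]$, and $\Phi(x)=\log x+\Phi_0+o(1)$ as $x\to\infty$, for a constant $\Phi_0$.

Take $h_1=n^{-1/4}$, $h_2=n^{-3/16}$ and $h_3=n^{-1/8}$, and put $\Lambda=\frac1{16}\log n=\log(h_{i+1}/h_i)$. For a small constant $\varepsilon>0$, let $\mathcal G$ be the event that
$$
|\log Z_h-n\phi(h)-\log h|\le\varepsilon\Lambda\quad\text{for all }h=jh_i,\ j\le9,\ i\le3 .
$$
By Propositions 3.1(a) and 4.3(a) and Lemma 4.2, $\mathbf Q(\mathcal G^c)$ decays faster than every power of $n$. We have $nh_3^9\to0$. So if $\varepsilon$ is small enough, then on $\mathcal G$,
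$$
|\Sigma(h_{i+1})-\Sigma(h_i)-\Lambda|\le\Lambda/100,\qquad i=1,2.\tag{4.4}
$$

Work on $\mathcal G$, and call $\zeta_i$ *small* if $\zeta_i\le h_2e^{\Lambda/3}$. Every $\zeta_i$ contributes a positive amount to $\Sigma(h_3)-\Sigma(h_2)$, and a small one contributes at least $2\Lambda/3-O(1)$. By (4.4), at most one is small.

If $\zeta_i$ is not small, then
$$
\Phi(h_2/\zeta_i)\le Ce^{-3\Lambda}\,\Phi(h_2e^{\Lambda/3}/\zeta_i)\le Ce^{-3\Lambda}\,\Phi(h_3/\zeta_i).
$$
Using (4.4) again, such terms contribute $O(\Lambda e^{-3\Lambda})=o(1)$ in total to $\Sigma(h_2)$. However, $\Sigma(h_2)\ge0.99\Lambda$ by (4.4) with $i=1$. Therefore $\zeta_1$ is small, $h_2/\zeta_1\to\infty$, and
$$
\Sigma(h_2)=\log(h_2/\zeta_1)+\Phi_0+o(1).
$$

It remains to find $\zeta_1$. Since $\zeta_2/h_2\to\infty$,
$$
\sum_{i\ge2}\frac1{\zeta_i}\sim\frac1{h_2}\sum_{i\ge2}\log\frac{\zeta_i+2h_2}{\zeta_i+h_2}=\frac{\log Z_{2h_2}-\log Z_{h_2}+O(1)}{h_2}\sim n\phi'(0).
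$$
By (4.2), $1/\zeta_1\sim\theta n$.

Let $f=\mathcal D_{h_2}\log Z$, which is smooth by Proposition 4.3(a). We have shown that, uniformly on $\mathcal G$,
$$
Z_0=(1+o(1))\,\frac{e^{f-\Phi_0}}{\theta nh_2}.\tag{4.5}
$$
Also, $Z_0\le e^f$ always, because $\Sigma\ge0$. By Proposition 3.1(a), $e^f/\mathbf Ee^f$ is bounded in $L^2$. The Cauchy–Schwarz inequality then shows that $\mathcal G^c$ contributes $o(\mathbf Ee^f/n)$ to both $\mathbf EZ_0$ and $\mathbf Ee^f$. Together with (4.5), this proves the proposition. ∎

Equation (4.5) also shows that $\log Z(G_n)-n\phi(0)+\log n$ is tight for $\beta>\beta_c$. This sharpens the growth rate found in [6].

## 5. Proofs of Theorems 1.1 and 1.2

Propositions 3.1 and 4.4 give three facts under $\mathbf Q$:

1. $L$ is uniformly integrable.
2. $\log L$ is tight.
3. $\log L$ satisfies the conclusion of Proposition 3.1(b).

The first two facts survive conditioning on $\mathcal S$. They give the tightness and contiguity claimed in Theorem 1.2.

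Let $\Psi=\mathbf 1_{\mathcal S}/(\mathbf Q(\mathcal S)L)$. Sample $M$ from $\mathbf Q(\cdot\mid\mathcal S)$, and then sample the arboreal gas on $M$. The resulting pair has density $\Psi$ with respect to $\mathbf P$. Its forest therefore has density $\mathbf E_{\mathbf P}(\Psi\mid F)$ with respect to the $\mathbf P$-law of $F$. We must show that this density tends to $1$ in $L^1(\mathbf P)$.

Fix $\delta>0$. For $\varphi_n$ approximating $\log L$ as in the third fact, and a constant $B$, put
$$
\Psi'=\mathbf 1_{\mathcal S}\min(e^{-\varphi_n},B)/\mathbf Q(\mathcal S).
$$
Then
$$
\mathbf E_{\mathbf P}|\Psi-\Psi'|\le\mathbf Q(\mathcal S)^{-1}\,\mathbf E_{\mathbf Q}\big|1-L\min(e^{-\varphi_n},B)\big|.
$$
First choose $B$ so large that $\mathbf Q(L<2/B)$ is small. Then choose $\varepsilon$ in Proposition 3.1(b) small, using uniform integrability. This makes the right side at most $\delta$ for all large $n$.

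The variable $\Psi'$ is a uniformly bounded function of a fixed number of cycle counts. By Proposition 2.2, $\mathbf E_{\mathbf P}(\Psi'\mid F)-\mathbf E_{\mathbf P}\Psi'\to0$ in $L^1$. Since $\mathbf E_{\mathbf P}\Psi=1$, we obtain
$$
\limsup_n\mathbf E_{\mathbf P}\big|\mathbf E_{\mathbf P}(\Psi\mid F)-1\big|\le2\delta .
$$
This proves Theorem 1.2. Theorem 1.1 now follows from Proposition 2.1. ∎

## Appendix A. Proof of Proposition 4.3(a)

Fix $\beta>\beta_c$ and let $h\in(0,1]$. Expectations refer to a $K$-tame law, and constants depend only on $d,\beta$ and $K$.

We use the following observation in both appendices. Fix $\alpha$, let $\eta$ be uniform among the other half-edges, and put $M^\circ=M^{\alpha^*\eta}$. For $\eta\ne\alpha^*$, this replaces $\{\alpha,\alpha^*\},\{\eta,\eta^*\}$ by $\{\alpha,\eta\},\{\alpha^*,\eta^*\}$. The map $(M,\eta)\mapsto(M^\circ,\alpha^*)$ is an involution, so for every $H\ge0$,
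$$
\mathbf EH(M^\circ,\alpha^*)\le K\,\mathbf EH(M,\eta).\tag{A.1}
$$

### A.1. Connection probabilities

In this subsection $M$ is any matching. Join a new vertex $\partial$ to each $v$ by an edge of weight $h_v$. Then $Z_h(M)$ is the partition function of the arboreal gas on the enlarged graph.

Let $M\setminus U$ be $M$ with all edges touching $U$ removed. Define
$$
\rho_M(U)=\frac{Z_h(M\setminus U)}{a^{|U|}Z_h(M)},\qquad\tau_M(u,v)=\sum_{P:u\to v}\beta^{|P|}\rho_M(V(P)),
$$
where $P$ ranges over self-avoiding paths in $M$ and $|P|$ is the number of edges of $P$.

Thus $\rho(U)$ is the probability that $\partial$ and the vertices of $U$ all lie in distinct trees. Likewise, $\tau(u,v)$ is the probability that $u$ and $v$ lie in one tree which avoids $\partial$. Adding an edge from such a tree to $\partial$ gives
$$
h\sum_v\tau(u,v)\le1,\qquad\rho(u)\le1/(1+h_u).\tag{A.2}
$$

Formula (4.1) expresses $a^{-n}Z_h$ as the partition function of a hard-core gas of pieces with negative activities. By the alternating sign property of the Mayer expansion [24], $-\log(a^{-n}Z_h)$ is a power series in $1/a$ with nonnegative coefficients. Since $Z_h>0$ for all $h\ge0$, Pringsheim's theorem shows that this series converges for all $h\ge0$.

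Group its terms according to the union of their pieces. We obtain weights $\omega(H)\ge0$, indexed by connected nonempty edge sets $H$ and not depending on $M$, such that
$$
\log Z_h(M)=n\log a-\sum_{H\subset M}\omega(H),\qquad\rho_M(U)=a^{-|U|}\exp\Big(\sum_{H\subset M,\ H\text{ touches }U}\omega(H)\Big).\tag{A.3}
$$
In particular, $\rho_M$ and $\tau_M$ are increasing in $M$, and $\rho(U)\ge a^{-|U|}$.

Removing an edge replaces it by two edges of weight $\beta$ to $\partial$. Hence $1\le Z_h(M-e)/Z_h(M)\le b^2$. So a switching changes $\log Z_h$, and each $\log\rho(U)$, by at most a constant.

Let $I(u,v)$ be the sum of $\omega(H)$ over those $H\subset M$ that touch both $u$ and $v$. Put $s(h)=\partial_h\log Z_h=\sum_u\rho(u)$.

**Lemma A.1.** $\ \sum_{u,v}\big(\tau(u,v)^2+I(u,v)\big)\le C\,(n-s'(h))$.

*Proof.* The diagonal terms are bounded. For $u\ne v$, let $D(u,v)=\rho(u)\rho(v)-\rho(\{u,v\})$. Differentiating in $h$ shows that $\sum_{u\ne v}D(u,v)\le-s'(h)$. By (A.3),
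$$
I(u,v)=\log\frac{\rho(u)\rho(v)}{\rho(\{u,v\})}\le a^2D(u,v).
$$

Expanding cofactors along paths shows that $\mathbf E\,\mathrm{adj}(A)/\mathbf E\det A$ has entries $\tau(u,v)$. Apply Lemma 4.1 with $B_1=\delta_u\delta_u^{\mathsf T}$ and $B_2=qq^{\mathsf T}$, where $q=\delta_v-(\tau(u,v)/\rho(u))\delta_u$. It shows that
$$
1+t_1\rho(u)+t_2\big(\rho(v)-\tau(u,v)^2/\rho(u)\big)+t_1t_2\,\rho(\{u,v\})
$$
is real stable. So the product of its linear coefficients is at least the coefficient of $t_1t_2$. This says that $\tau(u,v)^2\le D(u,v)$. ∎

Finally, splitting (4.1) according to the piece that covers $u$ gives
$$
\frac1{\rho_M(u)}=a-\beta b\sum_{uv\in M,\ v\ne u}\rho_{M\setminus u}(v)-\frac1{\rho_M(u)}\sum_{\Gamma\ni u}\beta^{|\Gamma|}\rho_M(V(\Gamma)),\tag{A.4}
$$
where $\Gamma$ ranges over oriented cycles.

### A.2. Cycles

From now on $M$ is perfect. For a half-edge $\alpha$, let $c_\alpha$ be the part of the sum $\tau_M(v(\alpha),v(\alpha^*))$ coming from paths that do not use the edge $\{\alpha,\alpha^*\}$. Put $c(u)=\sum_{v(\alpha)=u}c_\alpha$ and $S=\sum_\alpha c_\alpha$.

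For every submatching of $M$, the last term of (A.4) has absolute value at most $Cc(u)$. Call $u$ *defective* if it is incident to a loop or a multiple edge. A defective vertex has $c(u)\ge1/C$.

**Lemma A.2.** *We have $\mathbf ES^2\le C/h^2$ and $\mathbf E\sum_\alpha c_\alpha^2\le(C/n)\,\mathbf E\sum_{u,v}\tau(u,v)^2$.*

*Proof.* A path counted by $c_\alpha$ either is a path of $M^\circ$ or visits $v(\eta)$. By the probabilistic meaning of $\tau$,
$$
c_\alpha\le C\,\tau_{M^\circ}(v(\alpha),v(\alpha^*))+\tau_M(v(\alpha),v(\eta)).\tag{A.5}
$$
Squaring and applying (A.1) gives the second claim. By (A.2), the same argument without squaring gives $\mathbf ES\le C/h$.

Each term of $S$ corresponds to a cycle with a distinguished half-edge. The terms whose cycle visits a given vertex $u$ sum to at most $d\sum_v\tau(u,v)\le d/h$. Cycles that avoid $v(\alpha)$ and $v(\eta)$ survive in $M^\circ$. Hence $S(M)\le CS(M^\circ)+C/h$.

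Multiply (A.5) by $S(M)$, and use this bound in the first term. Then (A.1) and (A.2) give
$$
\mathbf E[c_\alpha S]\le\frac C{nh}\,\mathbf E\Big[S+\frac1h\Big].
$$
Summing over $\alpha$ proves the first claim. ∎

### A.3. Messages

If $\alpha$ is at $u$ and $\alpha^*$ is at $v\ne u$, let $x_\alpha=\rho_{M\setminus v}(u)$. If $\alpha$ belongs to a loop, let $x_\alpha=1/b$. By (A.2) and (A.3), $x_\alpha\in[1/a,1/b]$. Define
$$
y_\alpha=(1/g-1/x_\alpha)_+,\qquad y'_\alpha=(g-x_\alpha)_+,
$$
so that $|x_\alpha-g|\le y_\alpha+y'_\alpha$.

**Lemma A.3.** *For every $\alpha$, $\mathbf Ey'_\alpha\le C/n$.*

*Proof.* Let $M'\subset M$ have a stub at $u$, and let $k\le d-1$ be the number of non-loop edges of $M'$ at $u$. Drop the cycle term in (A.4) and compare with (4.3). This gives
$$
(g-\rho_{M'}(u))_+\le\kappa_2\Big((d-1-k)g+\sum_{uv\in M',\ v\ne u}(g-\rho_{M'\setminus u}(v))_+\Big).
$$

Iterating, we get $y'_\alpha\le g\sum_{\ell\ge1}\kappa_2^\ell W_\ell$. Here $W_\ell$ counts the non-backtracking walks that first cross from $\alpha^*$ to $\alpha$, then take $\ell$ further steps, and revisit a vertex for the first time at the last step.

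Such a walk is specified by one of $(d-1)^\ell$ sequences of choices of outgoing half-edges. Fix a sequence, and suppose that it gives such a walk. Exchange the partner of the last outgoing half-edge with any of the $N-2\ell-1$ half-edges not used up to that point. The earlier steps are unchanged.

Each resulting matching arises in at most $d(\ell+1)$ ways, since the original partner lies at a visited vertex. By tameness, the sequence gives such a walk with probability at most $C\ell/n$. (For $\ell\ge N/4$ this bound is trivial.) Thus
$$
\mathbf Ey'_\alpha\le\frac Cn\sum_\ell\ell\,((d-1)\kappa_2)^\ell\le\frac Cn,
$$
by (4.3). ∎

**Lemma A.4.** *If $h\ge n^{-1/4}$, then $\mathbf E\sum_{u,v}I(u,v)\le Cn$ and $\mathbf E\sum_\alpha(c_\alpha^2+y_\alpha^2)\le C$.*

*Proof.* Let $\alpha$ be at $u$, and write $\eta\sim\alpha$ for the other $d-1$ half-edges at $u$. Since $\psi$ is increasing and concave, with $\psi(0)=0$ and $\psi(w)=\kappa_1w$,
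$$
\beta-\beta bx_{\eta^*}=\psi(1/x_{\eta^*}-b)\ge\psi(w)-\kappa_1y_{\eta^*}.
$$
Suppose $u$ is not defective. Apply (A.4) to $M\setminus v(\alpha^*)$ and use the monotonicity of $\rho$. We obtain
$$
\frac1{x_\alpha}\ge\frac1g-\kappa_1\sum_{\eta\sim\alpha}y_{\eta^*}-Cc(u),\qquad\text{and so}\qquad y_\alpha\le\kappa_1\sum_{\eta\sim\alpha}y_{\eta^*}+Cc(u).\tag{A.6}
$$
At a defective vertex the second inequality is trivial.

Sum (A.6) over $\alpha$ and use $(d-1)\kappa_1=1-h/w$. This gives $\sum_\alpha y_\alpha\le CS/h$. By Lemma A.2, for all $h\in(0,1]$,
$$
\mathbf E\Big(\sum_\alpha y_\alpha\Big)^2\le C/h^4.\tag{A.7}
$$

Next, (A.4) for $M$ itself gives
$$
|\rho(u)-\phi'(h)|\le C\Big(c(u)+\sum_{v(\alpha)=u}|x_{\alpha^*}-g|\Big).
$$
Hence $\mathbf E|s(h)-n\phi'(h)|\le C/h^2$. By (4.2), $s$ is convex and decreasing in $h$. So for $h\ge n^{-1/4}$,
$$
\mathbf E(-s'(h))\le\frac2h\,\mathbf E\big(s(h/2)-s(h)\big)\le Cn+C/h^3\le Cn .
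$$
Lemmas A.1 and A.2 now give the claimed bounds on $I$ and on $c_\alpha$.

To bound $\sum y_\alpha^2$, square (A.6) and sum over $\alpha$. Since $\frac32(d-1)\kappa_1^2\le\frac34$, the diagonal terms can be absorbed into the left side. This leaves
$$
\sum_\alpha y_\alpha^2\le C\sum_\alpha c_\alpha^2+C\sum_\alpha\sum_{\alpha'\sim\alpha}y_{\alpha^*}\,y_{\alpha'^*}.\tag{A.8}
$$
Defective vertices contribute at most $C\sum_\alpha c_\alpha^2$ to the double sum.

Let $\alpha\sim\alpha'$ be at a non-defective vertex $u$, and put $v_1=v(\alpha^*)$ and $v_2=v(\alpha'^*)$. Form $M^\circ$ as in (A.1), and put $z=v(\eta)$ and $z'=v(\eta^*)$. Except with probability $O(1/n)$, neither $z$ nor $z'$ lies in $\{u,v_1,v_2\}$.

In that case $M^0=M\setminus\{u,z,z'\}$ is contained in both $M^\circ\setminus z'$ and $M^\circ\setminus u$. Therefore
$$
\rho_{M^0}(v_1)\le x_{\alpha^*}(M^\circ),\qquad\rho_{M^0}(v_2)\le x_{\alpha'^*}(M^\circ).
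$$
By (A.3), we also have
$$
\log\rho_{M\setminus u}(v_i)-\log\rho_{M^0}(v_i)\le I(v_i,z)+I(v_i,z').
$$
Now $y$ is a bounded, increasing, Lipschitz function of $\log x$. It follows that
$$
y_{\alpha^*}(M)\,y_{\alpha'^*}(M)\le y_{\alpha^*}(M^\circ)\,y_{\alpha'^*}(M^\circ)+C\sum_{i=1,2}\big(I(v_i,z)+I(v_i,z')\big).
$$

Take expectations, apply (A.1) to the first term on the right, and sum over $\alpha$ and $\alpha'$. The expectation of the double sum in (A.8) is then at most
$$
C+\frac Cn\,\mathbf E\Big(\sum_\alpha y_\alpha\Big)^2+\frac Cn\,\mathbf E\sum_{u,v}I(u,v).
$$
This is bounded, by (A.7) and the assumption $h\ge n^{-1/4}$. ∎

### A.4. The effect of a switching

For $e=\{\alpha,\alpha^*\}\in M$, let $r_e=Z_h(M)/Z_h(M-e)\in[b^{-2},1]$. Suppose that $u=v(\alpha)$ is not defective, and let $v=v(\alpha^*)$. Separating the pieces that contain $e$ in (4.1) gives
$$
r_e=1-\beta b\,\rho_{M-e}(u)\,x_{\alpha^*}-2\beta\,\tau_{M-e}(u,v).
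$$

By monotonicity, $\tau_{M-e}(u,v)\le c_\alpha$ and $\rho_{M-e}(u)\ge x_\alpha$. Moreover, the first inequality in (A.6) holds for $1/\rho_{M-e}(u)$, with the same proof. Bounding defective edges by their $c$ terms, we conclude from Lemmas A.3 and A.4 that
$$
\mathbf E\sum_{e\in M}\big(\log r_e-\log(1-\kappa_2)\big)^2\le C\,\mathbf E\sum_\alpha(y_\alpha^2+y'_\alpha+c_\alpha^2)\le C.\tag{A.9}
$$

Now let $\alpha,\eta$ be independent and uniform. If they lie in the same edge, the switching does nothing. Otherwise, let $e_1,e_2$ be their edges. By (A.3),
$$
\log Z_h(M)-\log Z_h(M-e_1-e_2)=\log r_{e_1}+\log r_{e_2}+\sum_{H\subset M,\ H\ni e_1,e_2}\omega(H).
$$
The last sum is at most $\min\big(2\log b,\ I(v(\alpha),v(\eta))\big)$. By Lemma A.4 and (A.9), the right side is within $Cn^{-1/2}$ of $2\log(1-\kappa_2)$ in $L^2$.

By tameness, the same holds with $M^{\alpha\eta}$ in place of $M$. Removing the edges at $\alpha$ and $\eta$ from $M$ or from $M^{\alpha\eta}$ leaves the same matching. Subtracting gives $\mathbf E(\Delta\log Z_h)^2\le C/n$. The other two requirements for smoothness are immediate. ∎

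## Appendix B. Proof of Proposition 4.3(b)

In this appendix there is no field, stubs play no role, and constants may also depend on $\lambda$. Let
$$
p=\frac\beta{1+\beta}\le\frac{1+|\lambda|n^{-1/3}}{d-1}.
$$
Let $\tau_M(u,v)$ now denote the probability that $u$ and $v$ are connected in bond percolation on $M$ with parameter $p$. Given all other edges, an edge of the arboreal gas is present with probability $p$ or $0$. So percolation dominates the arboreal gas.

**Lemma B.1.** *For every matching $M$ and vertex $u$, we have $\sum_v\tau_M(u,v)\le C\sqrt n$.*

*Proof.* Comparison with a binomial branching process shows that the cluster of $u$ has at least $j$ vertices with probability at most $C(j^{-1/2}+n^{-1/3})$; see [20]. By Markov's inequality, there is $k=O(n^{2/3})$ such that the largest cluster has at least $k$ vertices with probability at most $1/2$.

A tree with maximum degree at most $d$ and at least $jdk$ vertices contains $j$ disjoint subtrees with at least $k$ vertices each. By the BK inequality, the largest cluster has at least $jdk$ vertices with probability at most $2^{-j}$. Taking $j=\lceil\log_2n\rceil$, the expected size of the cluster of $u$ is $O(n^{1/3}\log n)$. ∎

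**Lemma B.2.** *Under a $K$-tame law, $\mathbf E\sum_{u,v}\tau(u,v)^2\le Cn$.*

*Proof.* Let $t_\alpha(x)=\tau_{M\setminus v(\alpha^*)}(v(\alpha),x)$, with $t_\alpha=0$ if $\alpha$ belongs to a loop. For $x\ne u=v(\alpha)$, a union bound over the first edge of a path gives
$$
t_\alpha(x)\le p\sum_{\eta\sim\alpha}t_{\eta^*}(x),\qquad\tau(u,x)\le p\sum_{v(\eta)=u}t_{\eta^*}(x).
$$
By the second inequality, it suffices to bound the expectation of $B=\sum_{\alpha,x}t_\alpha(x)^2$. For large $n$ we have $(d-1)p^2\le3/4$. So the first inequality gives
$$
B\le Cn+C\sum_\alpha\sum_{\alpha'\sim\alpha}\sum_xt_{\alpha^*}(x)\,t_{\alpha'^*}(x).
$$
We show that each sum over $x$ has bounded expectation.

Form $M^\circ$ as in (A.1), and define $u,v_1,v_2,z,z'$ as in Appendix A. Let $M^0$ be $M\setminus u$ with the edge containing $\eta$ removed, so that $M^0\subset M^\circ$. By the BK inequality,
$$
0\le\tau_{M\setminus u}(v_i,x)-\tau_{M^0}(v_i,x)\le\tau_M(v_i,z)\tau_M(z',x)+\tau_M(v_i,z')\tau_M(z,x).
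$$
By Lemma B.1, the right side is bounded after summing over $x$ and averaging over $\eta$. Since connection probabilities are at most $1$,
$$
\mathbf E\sum_xt_{\alpha^*}(x)\,t_{\alpha'^*}(x)\le C+\mathbf E\sum_x\tau_{M^\circ}(v_1,x)\,\tau_{M^\circ}(v_2,x).
$$

Except with probability $O(1/n)$, the partner of $\alpha'$ is unchanged by the switching. The exceptional case contributes $O(n^{-1/2})$, by Lemma B.1. In the remaining case, (A.1) replaces $v_1$ by a nearly uniform vertex. Two further applications of Lemma B.1 then bound the last expectation by a constant. ∎

Let $e=\{\alpha,\alpha^*\}$ have endpoints $u,v$, and put $c_\alpha=\tau_{M-e}(u,v)$. For every submatching $M'\subset M$ containing $e$,
$$
Z(M')/Z(M'-e)=b-\beta\,\mathrm{Prob}(u\leftrightarrow v)\in[1,b],
$$
where the probability refers to the arboreal gas on $M'-e$. By domination, the logarithm of this ratio is within $\beta c_\alpha$ of $\log b$.

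A switching removes two edges and inserts two others. Hence $|\Delta\log Z|\le2\log b$, and
$$
|\Delta\log Z|\le\beta\big(c_\alpha(M)+c_\eta(M)+c_\alpha(M^{\alpha\eta})+c_\eta(M^{\alpha\eta})\big).
$$
Inequality (A.5) holds for percolation with $C=1$, for the same reason as before. So (A.1) and Lemma B.2 give $\mathbf E\sum_\alpha c_\alpha^2\le C$. By tameness, $\mathbf E(\Delta\log Z)^2\le C/n$. ∎
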